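\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\ex}{\mathop{\mathbb{E}}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\Hh}{\mathbf{H}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\begin{center}
\Large\bfseries Polynomial inverse theorem for the $\U^k(\F_p^n)$ norm\\ in the high characteristic
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
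\end{center}

\begin{abstract}
We prove the inverse theorem for the Gowers norm $\U^k(\F_p^n)$ with polynomial bounds, for every $k$ and every prime $p\geq k$. For $k\geq5$, the best previous bound was quasipolynomial. The result follows from a polynomial structure theorem for Freiman multihomomorphisms, which holds in every characteristic. The proof is an iteration with two alternating moves. The first lowers the rank of the errors in an approximately linear system of multilinear forms, at the expense of density. The second restores the density by means of a weak form of the polynomial Bogolyubov conjecture, which we also prove.
\end{abstract}

\section{Introduction}

Throughout, $p$ is a fixed prime, $\omega=\exp(2\pi i/p)$ and $\mathbb D$ is the closed unit disc. We study the bounds in the inverse theory of the following norms.

\begin{defin}
For a function $f:G\to\mathbb C$ on a finite abelian group, put $\partial_af(x)=f(x+a)\overline{f(x)}$. The \emph{uniformity norm} $\|f\|_{\U^k}$ is given by
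\[\|f\|_{\U^k}^{2^k}=\ex_{x,a_1,\dots,a_k\in G}\partial_{a_1}\cdots\partial_{a_k}f(x).\]
\end{defin}

These norms come from Gowers's proof of Szemer\'edi's theorem~\cite{Gow}. On $\F_p^n$, the phase of a polynomial of degree at most $k-1$ has $\U^k$ norm $1$. The inverse problem asks whether every bounded function of large norm correlates with such a phase. Green and Tao~\cite{GT} and Samorodnitsky~\cite{Sam} showed that it does when $k=3$. Bergelson, Tao and Ziegler~\cite{BTZ,TZ1} settled the \emph{high characteristic} case $p\geq k$, and Tao and Ziegler~\cite{TZ2} the remaining cases, where non-classical polynomials are needed. The proofs for general $k$ gave no bounds.

\medskip
\noindent\textbf{Quantitative aspects.} The polynomial Gowers inverse conjecture predicts that the correlation is at least a power of the norm. For $k=3$ this follows from the proof of Marton's conjecture by Gowers, Green, Manners and Tao~\cite{GGMT1,GGMT2}. For $k=4$, Mili\'cevi\'c~\cite{MilU4} obtained a quasipolynomial bound, and Green and Peluse~\cite{GP} recently obtained a polynomial one. (They also report an independent proof for $p\geq5$ by Albinhassan, Kelbel, Mercuri and Michalewski.) For general $k\leq p$, Gowers and Mili\'cevi\'c~\cite{GM} gave a bound involving iterated exponentials, which Mili\'cevi\'c~\cite{MilUk} improved to $\exp(-\log^{O(1)}(2/c))$ for functions of norm at least $c$. We prove the conjecture in the whole of the high characteristic range.

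\begin{theorem}[Inverse theorem for $\U^k$ norm]\label{inverse}
Let $2\leq k\leq p$. There is a constant $C=C(p,k)$ with the following property. If $f:\F_p^n\to\mathbb D$ satisfies $\|f\|_{\U^k}\geq c>0$, then there is a polynomial $q:\F_p^n\to\F_p$ of degree at most $k-1$ such that
\[\Big|\ex_{x\in\F_p^n}f(x)\omega^{q(x)}\Big|\geq(c/2)^C.\]
\end{theorem}

Constant functions show that this is optimal apart from the value of $C$. As in~\cite{GM,MilU4,MilUk}, the theorem comes from a result on \emph{Freiman multihomomorphisms}. These are maps on subsets of $G_1\times\dots\times G_k$ that become Freiman homomorphisms whenever all variables but one are fixed. Here and below, vector spaces are finite-dimensional and over $\F_p$.

\begin{theorem}[Structure theorem for Freiman multihomomorphisms]\label{multihom}
Let $p$ be any prime, let $G_1,\dots,G_k,H$ be vector spaces and let $A\subseteq G_1\times\dots\times G_k$ have density $c>0$. Every Freiman multihomomorphism $\varphi:A\to H$ agrees with a multiaffine map on a subset of $A$ of density at least $(c/2)^{C}$, where $C=C(p,k)$.
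\end{theorem}

Most of the paper is about approximately linear systems of forms. The \emph{analytic rank} of a multilinear form $T$ is $\|T\|=-\log_p\bias T$, where $\bias T=\ex\omega^{T}$. Let $E$ be the space of $d$-linear forms on $Y_1\times\dots\times Y_d$. A \emph{system} is a collection $(\phi_x)_{x\in A}$ of elements of $E$, indexed by a subset $A$ of a vector space $G$. A tuple $(a_1,\dots,a_{2j})$ is \emph{additive} if $\sum_i(-1)^ia_i=0$. Its \emph{error} is $\sum_i(-1)^i\phi_{a_i}$, and it is \emph{$t$-respected} if its error has analytic rank at most $t$.

\begin{theorem}[Structure theorem for approximately linear systems]\label{systems}
Let $p$ be any prime, $d\geq2$ and $r\geq1$. Suppose that at least $p^{-r}|G|^3$ additive quadruples in $A$ are $r$-respected by the system $(\phi_x)_{x\in A}$. Then there is an affine map $\Phi:G\to E$ such that $\|\phi_x-\Phi(x)\|\leq Cr$ for at least $p^{-Cr}|G|$ elements $x\in A$, where $C=C(p,d)$.
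\end{theorem}

\noindent\textbf{Comparison with previous works.} Systems of this kind were studied by Kazhdan and Ziegler~\cite{KZ}, and they are the starting point of~\cite{MilU4,MilUk}. The case $d=2$ of Theorem~\ref{systems} is Proposition~1.2 of Green and Peluse~\cite{GP}. A key tool there is a theorem which places the intersection of two independent random subspaces inside a fixed subspace. We use an elementary approximate statement instead (Lemma~\ref{intersect}). Its advantage is that the fixed subspace is a sum of boundedly many of the given ones, so it inherits their multilinear dependence on other variables. Its drawback is an error term, which we remove by iteration.

The plan of lowering a rank by a constant factor at linear cost is taken from the work of Moshkovitz and Zhu~\cite{MZ} and of Chen and Ye~\cite{CY} on partition rank. Lemma~\ref{division} is a counterpart of their differential Schur complement and elimination arguments, with a different proof. Covering errors by random slices, and the splicing argument in Section~\ref{secall}, are adapted from~\cite{MilU4}. Theorem~\ref{bog} is an analogue for dense sets of a theorem of Cohen and Zakharov~\cite{CZ} on moderate doubling in $\F_2^n$, and its proof uses the $p\times p$ array of~\cite{GGMT2}. The only deep result that we quote is Marton's conjecture.

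\medskip
\noindent\textbf{Brief overview of the proof.} We reduce Theorem~\ref{systems} with parameter $r$ to the same theorem with parameter $r/2$, at an additive cost $O(r)$.
\begin{itemize}
\item[\textbf{Step 1.}] \emph{Reducing the rank of errors.} We alter each $\phi_x$ by a form of rank $O_\eps(r)$, so that a proportion $p^{-O_\eps(r)}$ of the quadruples become $\eps r$-respected.
\item[\textbf{Step 2.}] \emph{Getting all additive $4p$-tuples respected.} We pass to a set of density $p^{-O_\eps(r)}$ in which every additive $4p$-tuple is $O(\eps r)$-respected.
\item[\textbf{Step 3.}] \emph{Restoring the density.} The $p$-fold sumset of this set has density at least $p^{-r/16-2}$ in a coset of a subspace of codimension $O_\eps(r)$. It carries a new system in which all quadruples are $O(\eps r)$-respected. The number of summands does not depend on $\eps$, so a small enough $\eps$ closes the iteration.
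\end{itemize}

\noindent\textbf{Low characteristic.} We do not prove the inverse theorem for $p<k$. Our argument does give polynomial correlation with a multilinear form for every $p$ and $k$ (Proposition~\ref{mlcorr}). What is missing is the passage from this form to a non-classical polynomial. That step is available for $k=4$ \cite[Lemma~2.5]{GP}, but for larger $k$ it is obstructed by approximately symmetric forms that are far from symmetric ones~\cite{MilSym}.

\medskip
\noindent\textbf{Paper organization.} Section~\ref{secprelim} collects known facts. Step~1 is outlined in Section~\ref{secover} and carried out in Sections~\ref{sectools} and~\ref{secrank}. Steps~2 and~3 occupy Sections~\ref{secall} and~\ref{secbog}. The last three sections prove Theorems~\ref{systems}, \ref{multihom} and~\ref{inverse}.

\section{Preliminaries}\label{secprelim}

\textbf{Notation and averaging.} Logarithms and entropies are to base $p$. Implicit constants may depend on $p$, $d$ and the $k$ of Theorems~\ref{inverse} and~\ref{multihom}. Any other dependence is shown by a subscript.

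Let $\Omega\subseteq X\times Y$ have density $\delta$. By H\"older's inequality, the tuples $(x,y_1,\dots,y_j)$ with all $(x,y_i)\in\Omega$ have density at least $\delta^j$. We call this \emph{resampling $y$}. Discarding those $x$ whose fibres have density below $\delta/2$ retains half of $\Omega$. When we \emph{fix} a parameter, or choose it as a function of other parameters, we always choose it so that the density in the remaining parameters does not drop. A subset of $G$ of density $\delta$ contains at least $\delta^4|G|^3$ additive quadruples.

A \emph{box} in a product of $m$ sets is a product of $m$ ordered pairs. A set of density $\delta$ contains a proportion at least $\delta^{2^m}$ of all boxes. The alternating sum of a multiaffine map over a box equals its multilinear part evaluated at the side differences.

\medskip
\noindent\textbf{Analytic rank.} The bias of a $d$-linear form $T$ is the probability that $T(y_1,\dots,y_{d-1},\cdot)$ is the zero functional. In particular, a linear form has analytic rank $0$ or $\infty$, and $\bias T\leq1-2^{1-d}$ if $T\neq0$. Also, $\bias T=\ex_{y_1}\bias T(y_1,\cdot)$, and non-zero scalar multiples have the same bias.

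\begin{lemma}[Lovett~\cite{Lov}]\label{lovett}
We have $\|T+T'\|\leq\|T\|+\|T'\|$. Restricting a variable to a subspace does not increase analytic rank. A product of two forms in complementary non-empty sets of variables has analytic rank at most $1$.
\end{lemma}

\noindent\textbf{Marton's conjecture.} We write $\Hh$ for entropy and $\I$ for mutual information. For independent $X,Y$, the Ruzsa distance is $d[X;Y]=\Hh(X-Y)-\frac12\Hh(X)-\frac12\Hh(Y)$; it depends only on the two distributions. We write $X_U$ for a uniform element of a subspace $U$.

\begin{theorem}[Gowers, Green, Manners and Tao~\cite{GGMT1,GGMT2}]\label{pfr}\leavevmode
\begin{itemize}
\item[(i)] Let $A\subseteq G$. If a map from $A$ to a vector space exactly respects at least $c|G|^3$ additive quadruples, then it agrees with an affine map on at least $(c/2)^{O(1)}|G|$ points of $A$.
\item[(ii)] For random variables $X,Y$ in a vector space, there is a subspace $U$ with $d[X;X_U]=O(d[X;Y])$.
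\end{itemize}
\end{theorem}

We also need the entropic Balog--Szemer\'edi--Gowers lemma \cite[Lemma~A.2]{GGMT1}. If $Z_3=Z_1+Z_2$, with no independence assumed, then
\begin{equation}\label{bsg}
\ex_{z\sim Z_3}d\big[(Z_1|Z_3=z);(Z_2|Z_3=z)\big]\leq\I(Z_1:Z_2)+\I(Z_1:Z_3)+\I(Z_2:Z_3).
\end{equation}
Finally, let $Y$, $Z$ and $X_U$ be independent. The standard inequality $\Hh(Y+Z+X_U)-\Hh(Y+Z)\leq\Hh(Z+X_U)-\Hh(Z)$, together with the fact that adding an independent variable does not decrease entropy, gives
\begin{equation}\label{kv}
\Hh(Y+X_U)\leq\Hh(Y+Z)+2d[Z;X_U],\qquad \dim U\geq\Hh(Z)-2d[Z;X_U].
\end{equation}

\section{Detailed overview of Step 1}\label{secover}

Consider first the bilinear forms $\phi_x=\ell_x\otimes h_x$, where $\ell_x$ is linear in $x$ and $h_x$ is arbitrary. All errors have rank at most $4$. For a shift $g$ and any $h$, we have
\[\phi_{x+g}-\phi_x-\ell_g\otimes h=\ell_{x+g}\otimes(h_{x+g}-h)-\ell_x\otimes(h_x-h).\]
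Adding the last term, with its sign, to $\phi_x$ produces the linear system $\ell_x\otimes h$.

We imitate this in general. We find spaces of linear forms $U_x$, and forms $B_g$, such that $\phi_{x+g}-\phi_x-B_g$ almost splits into a part involving $U_x$ and a part involving $U_{x+g}$. We add the first part to $\phi_x$. Differences of the corrected forms then have two descriptions, one through $x$ and one through $x+g$. These two points are independent, and we use this to confine the errors to a fixed subspace, up to small rank.

For $d>2$ we run this argument in one variable $v$ at a time. The variables $z$ that have not yet been treated act as parameters, and the spaces $U_x$ depend on them. The splitting must then be multilinear in $z$, and Lemma~\ref{division} provides this.

\section{Intersections, covering and division}\label{sectools}

In this section and the next, fix $r\geq1$ and $\eps\in(0,1)$. A quantity is \emph{small} if it is $O(\eps r)$ and \emph{bounded} if it is $O_\eps(r)$. A subset of a finite set is \emph{dense} if it has density at least $p^{-O_\eps(r)}$. A statement using these words means that, for any choice of constants in its hypotheses, there is a uniform choice of constants in its conclusion. \emph{The constants in the word `small' never depend on $\eps$, nor on the constants in `bounded' and `dense'.} This will hold because we only ever add $O(1)$ small quantities.

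Split the variables as $(z,v,w)\in Z\times V\times W$, where $Z=Z_1\times\dots\times Z_m$ with $m\geq0$, and $W=W_1\times\dots\times W_l$ with $l\geq1$. For a form $T$ on $V\times W$ and a subspace $S\leq V^*$, let $\|T\|_S$ be the analytic rank of the restriction of $T$ to $S^\perp\times W$. We say that $T$ is \emph{small modulo $S$} if $\|T\|_S$ is small. This quantity is subadditive in $T$ and decreasing in $S$. Moreover,
\begin{equation}\label{norms}
\|T\|_{S\cap S'}\leq\|T\|_S+\|T\|_{S'},\qquad\|T\|_{S'}\leq\|T\|_S+\dim\big((S+S')/S'\big).
\end{equation}
For the first inequality, write $(S\cap S')^\perp=S^\perp\oplus V'$ with $V'\leq S'^\perp$ and use Lemma~\ref{lovett}. For the second, the bias on $S'^\perp$ is an average of non-negative numbers over $v\in S'^\perp$, and we keep only those $v\in(S+S')^\perp$.

A \emph{family} $P$ is a finite list of multilinear forms $\alpha(z_I,v)$, where $I\subseteq[m]$ may vary with $\alpha$. It is \emph{bounded} if its length $|P|$ is. We use the following notation.
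\begin{itemize}
\item $P+P'$ is the concatenation of two families.
\item $P(z)\leq V^*$ is the span of the functionals $\alpha(z_I,\cdot)$ with $\alpha\in P$.
\item $\langle P\rangle\leq E$ consists of the forms $\sum_{\alpha\in P}\alpha(z_I,v)c_\alpha(z_{[m]\setminus I},w)$ with $c_\alpha$ multilinear. If $T\in\langle P\rangle$, then $\|T\|\leq|P|$, and $\|T(z)\|_{P(z)}=0$ for all $z$.
\item For $u=(u_1,\dots,u_n)\in Z^n$, the family $P^u$ consists of the forms obtained from members of $P$ by replacing some, or none, of the variables $z_i$ by $i$th coordinates of points $u_j$. Thus $P\subseteq P^u$, $|P^u|\leq(n+1)^m|P|$ and $(P+P')^u=P^u+P'^u$.
\item For $T,T'\in E$, we write `$T\equiv T'\bmod P$ at $z$' if $(T-T')(z)$ is small modulo $P(z)$.
\end{itemize}

\begin{lemma}[Intersections]\label{intersect}
Let $\Omega\subseteq\Xi\times\Theta\times\Theta'$ be dense. Let $S_{\xi,\theta}$ and $S'_{\xi,\theta'}$ be subspaces of $V^*$, the former of bounded dimension. There is $n=O_\eps(1)$ such that the following holds for a dense set of tuples $(\xi,\theta,\theta',\theta'_1,\dots,\theta'_n)$. We have $(\xi,\theta,\theta')\in\Omega$, and every form that is small modulo both $S_{\xi,\theta}$ and $S'_{\xi,\theta'}$ is small modulo $\sum_{j=1}^nS'_{\xi,\theta'_j}$.
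\end{lemma}

\begin{proof}
Choose $n$ so that $\dim S_{\xi,\theta}\leq(n+1)\eps r$ always. Resample $\theta'$ to get a dense set of tuples $(\xi,\theta,\theta'_0,\dots,\theta'_n)$, and put $I_j=S_{\xi,\theta}\cap S'_{\xi,\theta'_j}$. The partial sums $I_0+\dots+I_j$ lie in $S_{\xi,\theta}$. Hence some $I_j$ has dimension at most $\eps r$ modulo the sum of the others. By symmetry, $j=0$ has this property for a proportion at least $1/(n+1)$ of the tuples. For those tuples, put $\theta'=\theta'_0$ and apply both parts of~\eqref{norms}.
\end{proof}

\begin{corollary}\label{affine}
Suppose that to each $(z,\lambda,\theta,\theta',\nu)$ in a dense set $\Omega$ we assign $e\in E$ with
\[e\equiv Q_{\lambda,\theta}\bmod P_{\lambda,\theta}\quad\text{and}\quad e\equiv Q'_{\lambda,\theta'}\bmod P'_{\lambda,\theta'}\quad\text{at }z.\]
Here the forms and the bounded families depend only on their subscripts. Then there are forms $Q''_\lambda$ and bounded families $P''_\lambda$ such that $e\equiv Q''_\lambda\bmod P''_\lambda$ at $z$ on a dense subset of $\Omega$.
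\end{corollary}

\begin{proof}
Let $\Omega'$ be the set of $(z,\lambda,\theta,\theta')$ with a dense fibre in $\Omega$. Suppressing $\lambda$, we have $Q_\theta\equiv Q'_{\theta'}\bmod P_\theta+P'_{\theta'}$ on $\Omega'$. Resample twice to get a dense set of $(z,\lambda,\theta,\theta_*,\theta',\theta'_*)$ for which all four pairs in $\{\theta,\theta_*\}\times\{\theta',\theta'_*\}$ give points of $\Omega'$. For any $e$ assigned to a point above $(z,\lambda,\theta,\theta')$, we then have
\[e\equiv Q_{\theta_*}\bmod P_\theta+P'_{\theta'_*}+P_{\theta_*}\quad\text{and}\quad e\equiv Q_{\theta_*}\bmod P'_{\theta'}+P_{\theta_*}.\]
Lemma~\ref{intersect}, with $\xi=(z,\lambda,\theta_*,\theta'_*)$, gives $e\equiv Q_{\theta_*}\bmod P_{\theta_*}+\sum_jP'_{\theta'_j}$ for a dense set of parameters. Choose $\theta_*,\theta'_*,\theta'_1,\dots,\theta'_n$ as functions of $\lambda$.
\end{proof}

The next lemma finds a subspace, spanned by slices of a form, modulo which the form is small. Write $W=W'\times W_l$. For given $n$ and $K$, a \emph{probe} is a tuple $(w^1,\dots,w^n,\bar w^1,\dots,\bar w^K)\in W'^n\times W_l^K$. Its \emph{points} are the $nK$ elements $(w^i,\bar w^j)$ of $W$.

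\begin{lemma}[Covering]\label{cover}
There are $n=O_\eps(1)$ and bounded $K$ with the following property. Let $T$ be a form on $V\times W$ such that $\|T(v,\cdot)\|$ is small for a dense set of $v$. Then, for a dense set of probes, $T$ is small modulo the span of the functionals $T(\cdot,w)$, where $w$ runs over the points of the probe.
\end{lemma}

\begin{proof}
Say that $\|T(v,\cdot)\|\leq t$ for a proportion $\delta\leq1/2$ of $v$, and let $n=\lceil\log(1/\delta)/\eps r\rceil$. Choose $w^1,\dots,w^n\in W'$ at random. Let $S_j\leq V^*$ be spanned by all $T(\cdot,w^i,\bar w)$ with $i\leq j$ and $\bar w\in W_l$. Then
\[a_j:=\ex p^{-\dim S_j}=\ex_v\big(\bias T(v,\cdot)\big)^j\geq\delta p^{-nt}\qquad(j\leq n).\]
As $a_0=1$, some $j<n$ satisfies $a_{j+1}\geq p^{-t-\eps r}a_j$. On the other hand, $a_{j+1}=\ex p^{-\dim S_j-\|T\|_{S_j}}$. The outcomes with $\|T\|_{S_j}>t+2\eps r$ contribute at most $p^{-t-2\eps r}a_j$ to this expectation. So the other outcomes contribute at least
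\[\beta:=\delta p^{-nt}p^{-t-\eps r}(1-p^{-\eps})=p^{-O_\eps(r)}.\]
Consequently, with probability at least $\beta/2$, both $\|T\|_{S_j}\leq t+2\eps r$ and $\dim S_j\leq\log(2/\beta)$.

Now $K$ uniform vectors fail to span a space of dimension $D$ with probability at most $p^{D-K}$. Take $K=\lceil\log(4n/\beta)\rceil$. For each outcome as above, with probability at least $1/2$ over $\bar w^1,\dots,\bar w^K$, the slices at the points of the probe span a space containing $S_j$.
\end{proof}

The last lemma turns information at individual points $z$ into a multilinear decomposition. It is important that the operator $\Pi$ does not depend on $T$.

\begin{lemma}[Division]\label{division}
There is $n=O_\eps(1)$ with the following property. To each bounded family $P$ and each $u\in Z^n$ one can assign a linear map $\Pi=\Pi_{P,u}:E\to E$ such that:
\begin{itemize}
\item[(i)] $T-\Pi T\in\langle P^u\rangle$ for all $T\in E$;
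\item[(ii)] if $T\equiv0\bmod P$ at every point of a dense set $Z_0\subseteq Z$, then $\|(\Pi_{P,u}T)(z)\|$ is small for a dense set of $(u,z)\in Z^n\times Z_0$.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on $m$. If $m=0$, take a linear projection $\pi$ of $V$ onto the common kernel of $P$, and set $\Pi T(v,w)=T(\pi v,w)$.

Let $m\geq1$ and write $z=(s,z')\in Z_1\times Z'$. We write $T[s]$ and $P[s]$ for the results of fixing the first variable. Members of $P$ that do not involve that variable are left unchanged.

\emph{Definition of $\Pi$.} The operator depends on parameters $g,s_0,\dots,s_{n_2}\in Z_1$, $u'\in Z'^{n_1}$ and $u''\in Z'^{n_3}$. The numbers $n_1,n_2,n_3=O_\eps(1)$ are supplied, in this order, by the inductive hypothesis, Lemma~\ref{intersect} and the inductive hypothesis. We regard these parameters as coordinates of $u\in Z^n$, and ignore the other coordinates of $u$.

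Let $\widetilde P=P^{u'}$, with substitutions made only in $z'$. By induction,
\begin{equation}\label{face}
T[g]-\Pi_{P[g],u'}T[g]=\sum_{\alpha\in\widetilde P}\alpha[g]\,c_\alpha,
\end{equation}
and we may choose the $c_\alpha$ to depend linearly on $T$. Let $P_1$ consist of the members of $\widetilde P$ that involve the first variable, and $P_0$ of the others. Put
\[T'=T-\sum_{\alpha\in P_1}\alpha\,c_\alpha\in E,\qquad P_*=\sum_{j=0}^{n_2}\widetilde P[s_j],\qquad(\Pi T)[s]=\Pi_{P_*,u''}\big(T'[s]\big).\]
The last expression is linear in $s$, so $\Pi T\in E$. We have $T-T'\in\langle P_1\rangle$. Also $T'[s]-(\Pi T)[s]\in\langle P_*^{u''}\rangle$, with coefficients that can be chosen linear in $s$. This proves~(i).

\emph{Proof of (ii).} Let $N(u',z')$ be the set of $g$ such that $(g,z')\in Z_0$ and $\|(\Pi_{P[g],u'}T[g])(z')\|$ is small. By induction, $g\in N(u',z')$ for a dense set of $(g,u',z')$. Counting additive quadruples, we get a dense set of $(u',z',s_0,s,s')$ for which
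\[s,\quad s',\quad s_0\quad\text{and}\quad g:=s'+s_0-s\]
all lie in $N(u',z')$. Take such a tuple, and form $T'$ using this $g$.

Since $T-T'\in\langle\widetilde P\rangle$, we have $T'\equiv0\bmod\widetilde P$ at every point of $Z_0$. By~\eqref{face}, we also have $T'\equiv0\bmod P_0$ at $(g,z')$. As $T'[s]=T'[s']+T'[s_0]-T'[g]$, the form $T'(s,z')$ is therefore small modulo each of
\[\widetilde P(s,z')\qquad\text{and}\qquad\widetilde P(s',z')+\widetilde P(s_0,z').\]
Apply Lemma~\ref{intersect} with $\xi=(u',z',s_0)$, $\theta=s$ and $\theta'=s'$. Then change variables from $s'$ to $g$. For a dense set of $(g,u',s_0,\dots,s_{n_2},s,z')$, we obtain $(s,z')\in Z_0$ and $T'[s]\equiv0\bmod P_*$ at $z'$. Finally, for each choice of the other parameters with a dense set of such $z'$, apply the inductive hypothesis to $T'[s]$ and $P_*$.
\end{proof}

\section{Reducing the rank of errors}\label{secrank}

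We keep the conventions of the previous section. The density of a set of quadruples is measured among all additive quadruples in $G$. The following proposition removes the dependence on the variable $v$.

\begin{proposition}\label{onevar}
Let $(\phi_x)_{x\in A}$ be a system, and write $e_q$ for the error of an additive quadruple $q$ in $A$. Suppose that $\|e_q(z,v,\cdot)\|$ is small for a dense set of $(q,z,v)$. Then there is a system $(\phi'_x)_{x\in A}$, with errors $e'_q$, such that $\|\phi'_x-\phi_x\|$ is bounded for all $x\in A$, and $\|e'_q(z,\cdot,\cdot)\|$ is small for a dense set of $(q,z)$.
\end{proposition}

\begin{proof}
Put $\phi_x=0$ for $x\notin A$. All congruences below are at $z$.

\begin{claim}\label{centre}
There are bounded families $U_x$ and forms $B_g\in E$ such that, for a dense set of $(x,g,z)$, we have $x\in A$ and
\[\phi_{x+g}-\phi_x\equiv B_g\bmod U_x+U_{x+g}.\]
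\end{claim}

\begin{proof}
Write $T_x=\phi_{x+g}-\phi_x$, suppressing $g$. By hypothesis, $\|(T_x-T_y)(z,v,\cdot)\|$ is small for a dense set of $(g,x,y,z,v)$ with $x\in A$. Resample $y$. For a dense set of $(g,x,y,y',z)$, all three differences between $T_x,T_y,T_{y'}$ then have small rank at $(z,v)$ for a dense set of $v$.

Apply Lemma~\ref{cover} to the three differences, using three independent probes, and fix the probes. Let $P_x$ be the family of forms $(z,v)\mapsto\phi_x(z,v,w)$, where $w$ runs over the points of the three probes. Put $K_x=P_x+P_{x+g}$. The slices of $T_x(z)$ at these points lie in $K_x(z)$. So, for a dense set of $(g,x,y,y',z)$,
\begin{equation}\label{triangle}
T_x\equiv T_y\bmod K_x+K_y,\quad T_x\equiv T_{y'}\bmod K_x+K_{y'},\quad T_y\equiv T_{y'}\bmod K_y+K_{y'}.
\end{equation}

Keep only those $(g,y,y',z)$ which occur with a dense set of $x$. For each $(g,y,y')$ with a dense set of such $z$, apply Lemma~\ref{division} to $T_y-T_{y'}$ and the family $K_y+K_{y'}$. Fix $u$ and replace every $P_x$ by $P_x^u$, which preserves~\eqref{triangle}. We obtain
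\[T_y-T_{y'}=e-e'+\Pi(T_y-T_{y'}),\qquad e\in\langle K_y\rangle,\quad e'\in\langle K_{y'}\rangle,\]
where the last term has small rank at $z$ for a dense subset of our tuples. Set $B=T_y-e$, which depends only on $(g,y,y')$. Then $B\equiv T_y\bmod K_y$ and $B\equiv T_{y'}\bmod K_{y'}$. By~\eqref{triangle},
\[T_x\equiv B\bmod K_x+K_y\qquad\text{and}\qquad T_x\equiv B\bmod K_x+K_{y'}.\]

Apply Lemma~\ref{intersect} with $\xi=(g,x,z)$, $\theta=y$ and $\theta'=y'$. It gives $T_x\equiv B\bmod K_x+\sum_jK_{y_j}$ for a dense set of $(g,x,z,y,y',y_1,\dots,y_n)$. Change variables by writing $y_j=x+h_j$. Fix $h_1,\dots,h_n$, and choose $y,y'$ as functions of $g$, so that $B$ becomes a function $B_g$ of $g$. The claim holds with $U_x=P_x+\sum_jP_{x+h_j}$.
\end{proof}

\begin{claim}\label{diffs}
There are forms $f_x,\psi_a\in E$ and bounded families $C_a$ such that $\|f_x-\phi_x\|$ is bounded for all $x$, and for a dense set of $(x,a,z)$ we have $x\in A$ and
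\begin{equation}\label{adjacent}
f_{x+a}-f_x\equiv\psi_a\bmod C_a.
\end{equation}
\end{claim}

\begin{proof}
Apply Lemma~\ref{division} to the congruences of Claim~\ref{centre}. Fix $u$ and replace every $U_x$ by $U_x^u$. For all $x,g$ we can write
\[\phi_{x+g}-\phi_x-B_g=e+e'+e'',\qquad e\in\langle U_x\rangle,\quad e'\in\langle U_{x+g}\rangle,\]
where $\|e''(z)\|$ is small for a dense set of $(x,g,z)$ with $x\in A$. Put $f^g_x=\phi_x+e$. Then $\|f^g_x-\phi_x\|$ is bounded, and on this dense set
\[f^g_x\equiv\phi_x\bmod U_x,\qquad f^g_x\equiv\phi_{x+g}-B_g\bmod U_{x+g}.\]
Resample $x$, call the second copy $x+a$, and put $x'=x+g$. For a dense set of $(z,a,x,x')$, the form $B_g$ cancels and we get
\begin{align*}
f^g_{x+a}-f^g_x&\equiv\phi_{x+a}-\phi_x\bmod U_x+U_{x+a},\\
f^g_{x+a}-f^g_x&\equiv\phi_{x'+a}-\phi_{x'}\bmod U_{x'}+U_{x'+a}.
\end{align*}
Corollary~\ref{affine}, with $\lambda=a$, $\theta=x$ and $\theta'=x'$, gives $\psi_a$ and $C_a$ such that $f^g_{x+a}-f^g_x\equiv\psi_a\bmod C_a$ for a dense set of $(z,a,x,g)$. Fix $g$ and put $f_x=f_x^g$.
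\end{proof}

Call $y$ a \emph{neighbour} of $x\in A$ at $z$ if~\eqref{adjacent} holds with $a=y-x$. For a dense set of $(y,z)$, the element $y$ is a neighbour of a dense set of $x$. Count additive quadruples in these sets, and then resample $y$. We get a dense set of $(z,x,a,b,y_1,\dots,y_4)$ such that each $y_i$ is a neighbour of each of $x$, $x+a$, $x+b$ and $x+a+b$. Let
\[e=f_{x+a+b}-f_{x+b}-f_{x+a}+f_x.\]
Using $y_1$, we have
\[f_{x+a}-f_x\equiv\psi_{y_1-x}-\psi_{y_1-x-a}\bmod C_{y_1-x}+C_{y_1-x-a}.\]
Using $y_2$, we get a similar expression for $f_{x+a+b}-f_{x+b}$. Thus $e$ is congruent to a form depending only on
\[\theta=(a,\ y_1-x,\ y_2-x-b),\]
modulo a bounded family depending only on $\theta$. Using $y_3$ and $y_4$ for the other two sides of the parallelogram, the same is true of
\[\theta'=(b,\ y_3-x,\ y_4-x-a).\]
The map $(x,a,b,y_1,\dots,y_4)\mapsto(\theta,\theta',x)$ is a bijection. So Corollary~\ref{affine}, with no $\lambda$ and with $\nu=x$, gives one form $Q$ and one bounded family $C$ such that $e\equiv Q\bmod C$ for a dense set of $(z,x,a,b)$.

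Resample $b$ and subtract, which cancels $Q$. For a dense set of $(q,z)$, the error of the additive quadruple $q$ in $A$, with respect to $(f_x)$, is then congruent to $0$ modulo $C$. Apply Lemma~\ref{division} to these errors, fix $u$, and put $\phi'_x=\Pi_{C,u}f_x$. As $\Pi_{C,u}$ is linear, it maps the errors of $(f_x)$ to those of $(\phi'_x)$. Also $\phi'_x-f_x\in\langle C^u\rangle$ has bounded rank. This completes the proof.
\end{proof}

\begin{corollary}\label{reduce}
Under the hypotheses of Theorem~\ref{systems}, for every $\eps\in(0,1)$ there is a system $(\phi'_x)_{x\in A}$ such that $\|\phi'_x-\phi_x\|=O_\eps(r)$ for all $x\in A$, and at least $p^{-O_\eps(r)}|G|^3$ additive quadruples in $A$ are $\eps r$-respected by it.
\end{corollary}

\begin{proof}
For a proportion at least $p^{-2r}$ of $(q,y_1,\dots,y_{d-1})$, the functional $e_q(y_1,\dots,y_{d-1},\cdot)$ is zero. Apply Proposition~\ref{onevar} with
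\[z=(y_1,\dots,y_{j-1}),\qquad v=y_j,\qquad w=(y_{j+1},\dots,y_d),\]
for $j=d-1,\dots,1$ in turn. Each conclusion is the hypothesis of the next application. At the end, a dense set of quadruples is $O(\eps r)$-respected. The implicit constant does not depend on $\eps$, so we may rescale $\eps$.
\end{proof}

\section{Getting all additive $4p$-tuples respected}\label{secall}

In this step the rank of the errors grows only by a constant factor, however low the density is.

\begin{proposition}\label{allgood}
Let $R\geq1$ and $0<t\leq R$. Suppose that at least $p^{-R}|G|^3$ additive quadruples in $A$ are $t$-respected by a system $(\phi_x)_{x\in A}$. Then there is $A'\subseteq A$ of density at least $p^{-O(R)}$ in $G$, in which every additive $4p$-tuple is $O(t)$-respected.
\end{proposition}

\begin{proof}
Let $K$ be a large constant, to be chosen later. Call an additive tuple in $A$ \emph{good} if it is $Kt$-respected, and \emph{bad} otherwise. Put $m=\lceil R/t\rceil$, so that $R\leq mt\leq2R$. Choose $y^1,\dots,y^m\in Y_1\times\dots\times Y_{d-1}$ at random. Say that a tuple \emph{survives} if its error $e$ satisfies $e(y^j,\cdot)=0$ for all $j$. This has probability $p^{-m\|e\|}$.

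Let $X$ be the density of surviving quadruples. Let $X'$ be the density of surviving bad quadruples plus that of surviving bad $12p$-tuples. Densities are taken among all additive tuples of the same length in $G$. Then $\ex X\geq p^{-3R}$ and $\ex X'\leq2p^{-KR}$. So there is a choice for which $X-\frac14p^{(K-3)R}X'\geq\frac12p^{-3R}$. For this choice,
\[X\geq\tfrac12p^{-3R}\qquad\text{and}\qquad X'\leq\zeta:=p^{(5-K)R}.\]

By Theorem~\ref{pfr}(i), the map $x\mapsto(\phi_x(y^j,\cdot))_{j\leq m}$ agrees with an affine map on a set $B\subseteq A$ of density at least $\beta=p^{-O(R)}$, where $\beta$ does not depend on $K$. Every additive tuple in $B$ survives. Hence the bad quadruples in $B$, and the bad $12p$-tuples in $B$, have density at most $\zeta$. Define
\[\delta_1=\beta^4/4,\qquad\delta_j=(\delta_1\delta_{j-1})^2/16,\]
and choose $K=O(1)$ so that $\zeta\leq\delta_{4p}/2$.

There are at least $2\delta_1|G|^3$ good quadruples in $B$. Let $A'$ be the set of elements that are the first entry of at least $\delta_1|G|^2$ of them. Then $|A'|\geq\delta_1|G|$. We show by induction on $j\leq4p$ that, for all $a_1,\dots,a_j\in A'$, there are at least $\delta_j|G|^{3j-1}$ tuples $(b_1,\dots,b_{3j})$ in $B$ with
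\begin{equation}\label{reps}
\sum_i(-1)^ia_i=\sum_i(-1)^ib_i,\qquad\Big\|\sum_i(-1)^i\phi_{a_i}-\sum_i(-1)^i\phi_{b_i}\Big\|\leq2jKt.
\end{equation}
For $j=1$ this follows from the definition of $A'$.

For $j>1$, concatenate the tuples for $(a_1,\dots,a_{j-1})$ with those for $a_j$. This gives at least $\gamma|G|^{3j-2}$ tuples, where $\gamma=\delta_1\delta_{j-1}$. They satisfy~\eqref{reps} with the bound $(2j-1)Kt$. Each value of the pair $(b,b')=(b_{3j-3},b_{3j-2})$ occurs in at most $|G|^{3j-4}$ of them.

At most $\gamma|G|^2/4$ pairs in $B^2$ have a difference with fewer than $\gamma|G|/4$ representations in $B-B$. At most $8\zeta|G|^2/\gamma\leq\gamma|G|^2/4$ pairs begin more than $\gamma|G|/8$ bad quadruples in $B$. So, for at least $\gamma|G|^{3j-2}/2$ of our tuples, there are at least $\gamma|G|/8$ pairs $(c,c')\in B^2$ such that $(b,b',c',c)$ is a good additive quadruple. Replace $(b,b')$ by $(c,c')$. The new tuple satisfies~\eqref{reps}. It also determines the old one, since the signed sum of each of the two concatenated blocks was prescribed. We obtain $\gamma^2|G|^{3j-1}/16$ tuples, as required.

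If $(a_1,\dots,a_{4p})$ is additive, then the tuples in~\eqref{reps} are additive $12p$-tuples in $B$, and their density exceeds $\zeta$. One of them is good, so $(a_1,\dots,a_{4p})$ is $(8p+1)Kt$-respected.
\end{proof}

\section{A weak Bogolyubov theorem}\label{secbog}

The polynomial Bogolyubov conjecture asks for a subspace of codimension $O(s)$ inside a bounded sumset of any set of density $p^{-s}$. It is open; see~\cite{HKL} for recent progress. The following substitute is enough for us.

\begin{theorem}\label{bog}
Let $s\geq1$ and $\eta\in(0,1)$, and let $A\subseteq G$ have density at least $p^{-s}$. There are a subspace $U$ of codimension $O_\eta(s)$ and a subset $B$ of a coset of $U$, with $|B|\geq p^{-\eta s-2}|U|$, such that every element of $B$ has at least $p^{-O_\eta(s)}|G|^{p-1}$ representations as a sum of $p$ elements of $A$.
\end{theorem}

\begin{proof}
Suppose that, given $L$, the random variable $Y$ lies in a coset of a space $U$. Its \emph{deficiency} is $\dim U-\Hh(Y|L)\geq0$. Deficiency does not increase under surjective linear maps or on adding an independent variable. It does not decrease under further conditioning.

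Let $\kappa$ be a sufficiently small constant multiple of $\eta^2$, and put
\[N=p^{\lceil1/\kappa\rceil},\qquad K=16p^{2+1/\kappa}\eta^{-2},\qquad\tau=\eta^{3+1/\kappa}/8.\]
Let $\vec X=(X_1,\dots,X_N)$ consist of independent uniform elements of $A$. For $\ell\in\F_p^N$, write $\ell\vec X=\sum_i\ell_iX_i$. For a subspace $\Lambda\leq\F_p^N$, write $\Lambda\vec X=(\ell\vec X)_{\ell\in\Lambda}$. Let $\pi_U$ be the quotient map $G\to G/U$.

\begin{claim}\label{stable}
There is a subspace $U$ of codimension $O_\eta(s)$ with the following property. If $U'\leq U$ has $\dim(U/U')\leq Ks$, and $\ell\notin\Lambda$, then $\pi_{U'}(\ell\vec X)$ has deficiency at most $\tau s$ in its coset of $U/U'$, given $\Lambda\vec X$ and $\pi_U\vec X$.
\end{claim}

\begin{proof}
Given $\Lambda\vec X$, the variable $\vec X$ lies in a coset of $\Lambda^\perp\otimes G$. Its deficiency there is at most $Ns$, because $\Hh(\Lambda\vec X)\leq\dim\Lambda\cdot\dim G$. The quantity
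\[\Psi_\Lambda(U)=(N-\dim\Lambda)\codim U-\Hh(\pi_U\vec X\mid\Lambda\vec X)\]
is the deficiency of its image under $\pi_U$, so it lies in $[0,Ns]$. For $U'\leq U$, the chain rule shows that $\Psi_\Lambda(U')-\Psi_\Lambda(U)$ is the deficiency of $\pi_{U'}\vec X$ in its coset of $\Lambda^\perp\otimes(U/U')$, given $\Lambda\vec X$ and $\pi_U\vec X$. This difference is therefore non-negative, and it bounds the deficiency in the claim.

Start with $U=G$, and pass to $U'$ whenever the claim fails. Each step increases $\sum_\Lambda\Psi_\Lambda$ by at least $\tau s$, so there are $O_\eta(1)$ steps.
\end{proof}

Fix this $U$. A \emph{labelled variable} is a pair $\bY=(Y;L)$ such that, given $L$, the variable $Y$ lies in a coset of $U$. Write $\D(\bY)$ for its deficiency. Using independent copies $(Y_i;L_i)$, define its \emph{children}
\[S\bY=(Y_1+\dots+Y_p;\ L_1,\dots,L_p),\qquad F_j\bY=(Y_1;\ Y_1+\dots+Y_j,L_1,\dots,L_j)\quad(2\leq j\leq p).\]
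The chain rule gives
\begin{equation}\label{conserve}
\D(S\bY)+\sum_{j=2}^p\D(F_j\bY)=p\D(\bY),\qquad\D(S\bY)\leq\D(\bY)\leq\D(F_j\bY).
\end{equation}

Let $\bX=(\lambda X_1;\ \lambda,\pi_UX_1)$, where $\lambda$ is an independent uniform element of $\F_p\setminus\{0\}$. Then $\D(\bX)\leq s$. The descendants of $\bX$ in the first $1/\kappa$ generations have two properties, both immediate by induction.
\begin{itemize}
\item[(a)] The law of the conditional distribution of $Y$ given $L$ is unchanged when $Y$ is multiplied by a non-zero scalar.
\item[(b)] Given the scalars $\lambda$ in its label, and after adding independent information to the label, the variable has the form $(\ell\vec X;\ \Lambda\vec X,\pi_U\vec X)$ with $\ell\notin\Lambda$.
\end{itemize}

\begin{claim}\label{sumflat}
$\D(S\bX)\leq\eta s$.
\end{claim}

\begin{proof}
Suppose not, and put $\rho(\bY)=\D(S\bY)/\D(\bY)\leq1$. Then $\rho(\bX)>\eta$. Starting from $\bX$, move to a child whenever this increases $\rho$ by at least $\kappa$. After at most $1/\kappa$ moves we stop at some $\bY$. Write $\rho=\rho(\bY)\geq\eta$ and $D=\D(\bY)$. All children of $\bY$ have ratio at most $\rho+\kappa$, and by~\eqref{conserve},
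\[\eta^{1+1/\kappa}s\leq D\leq p^{1/\kappa}s.\]

Take a $p\times p$ array $(Y_{ij})$ of independent copies of $\bY$, with $i,j\in[p]$. Condition throughout on all their labels. Let $\vec R=(R_i)$ be the row sums, $\vec C=(C_j)$ the column sums and $\Sigma$ the total sum. Then
\[\Hh(\vec C\mid\Sigma)=(p-1)\dim U-p\D(S\bY)+\D(SS\bY).\]
Next, reveal $C_p,\dots,C_2$ in this order. When revealing $C_j$, condition also on all entries in later columns. This gives
\[\Hh(\vec C\mid\vec R)\geq\sum_{j=2}^p\Hh\big(C_j\mid(Y_{i1}+\dots+Y_{ij})_{i\in[p]}\big)=(p-1)\dim U-\sum_{j=2}^p\D(SF_j\bY).\]
Subtracting, and using~\eqref{conserve}, we obtain
\[0\leq\I(\vec R:\vec C\mid\Sigma)\leq(\rho+\kappa)(p-\rho)D+\D(SS\bY)-p\rho D.\]
Since also $\D(SS\bY)\leq(\rho+\kappa)\rho D$, it follows that
\begin{equation}\label{array}
\I(\vec R:\vec C\mid\Sigma)\leq p\kappa D\qquad\text{and}\qquad\D(SS\bY)\geq(\eta^2-p\kappa)D.
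\end{equation}

Put $Z_1=\sum iY_{ij}$, $Z_2=\sum jY_{ij}$ and $Z_3=Z_1+Z_2$. These are functions of the row sums, the column sums and the sums along the diagonals $i+j=\text{const}\pmod p$, respectively. Any two of these three partitions form the rows and columns of a rearranged array. So~\eqref{array} bounds all three pairwise mutual informations, given $\Sigma$, by $p\kappa D$.

Let $w$ be a random value of the tuple consisting of the labels, $\Sigma$ and $Z_3$. Let $Z_w$ be $Z_1$ conditioned on $w$. By~\eqref{bsg} and Theorem~\ref{pfr}(ii), there are subspaces $U_w\leq U$ with
\[\ex_wd[Z_w;X_{U_w}]=O(\kappa D).\]
The triple $(Z_1,Z_3,\Sigma)$ is a surjective linear image of the array, so $Z_w$ has average deficiency at most $p^2D$. By~\eqref{kv}, $\ex_w\dim(U/U_w)\leq2p^2D$.

Let $(Y;L)$ be a further independent copy of $\bY$. By~(a), $Y+Z_1$ has the deficiency of a sum of $p(p-1)+1\leq p^2$ independent copies of $\bY$. This is at least $\D(SS\bY)$, and conditioning on $w$ does not decrease it. Let $\Delta_w$ be the deficiency of $Y+X_{U_w}$ given $L$. Equivalently, $\Delta_w$ is the deficiency of $\pi_{U_w}Y$ in its coset of $U/U_w$, given $L$. By~\eqref{kv} and~\eqref{array},
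\[\ex_w\Delta_w\geq(\eta^2-O(\kappa))D\geq\eta^2D/2.\]
As $\Delta_w\leq D$, we have $\Delta_w\geq\eta^2D/4$ with probability at least $\eta^2/4$. By Markov's inequality, some such $w$ also has $\dim(U/U_w)\leq16p^2\eta^{-2}D\leq Ks$. For this $w$ we have $\Delta_w>\tau s$, which contradicts~(b) and Claim~\ref{stable}.
\end{proof}

The $p$ scalars in the label of $S\bX$ all equal $1$ with probability at least $p^{-p}$. So $X_1+\dots+X_p$ has deficiency at most $p^p\eta s$, given $\pi_UX_1,\dots,\pi_UX_p$. By Markov's inequality, we can fix these $p$ cosets so that they occur with probability at least $|G/U|^{-p}/4$, and the conditional law $\mu$ of the sum has deficiency $\sigma\leq2p^p\eta s$.

Let $B$ be the set of $u$ with $\mu(u)\geq1/(4|U|)$. Then $\mu(B)\geq3/4$ and
\[\dim U-\sigma\leq1+\mu(B)\log|B|+(1-\mu(B))\dim U.\]
Hence $|B|\geq p^{-2\sigma-2}|U|$. Each $u\in B$ has at least $|A|^p|G/U|^{-p}/(16|U|)\geq p^{-O_\eta(s)}|G|^{p-1}$ representations. The theorem follows on replacing $\eta$ by $\eta/(4p^p)$.
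\end{proof}

\section{Structure theorem for approximately linear systems}

\begin{proof}[Proof of Theorem~\ref{systems}]
Say that $F$ is \emph{admissible for $r$} if the theorem holds for the parameter $r$, with $F$ in place of $Cr$, for all spaces and all systems. The hypothesis becomes weaker as $r$ grows.

First let $r=32$. Non-zero forms have analytic rank bounded below in terms of $p$ and $d$. So Corollary~\ref{reduce}, with a small enough constant $\eps$, gives a system in which a constant proportion of the quadruples have zero error. By Theorem~\ref{pfr}(i), some constant is admissible for all $r\leq32$.

It now suffices to show that, if $r>32$ and $F$ is admissible for $r/2$, then $F+O(r)$ is admissible for $r$. Summing a geometric series then proves the theorem.

Apply Corollary~\ref{reduce} to get a system $(\phi'_x)_{x\in A}$. Apply Proposition~\ref{allgood} to it, with $t=\eps r$ and $R=O_\eps(r)$. We obtain $A'\subseteq A$ of density at least $p^{-s}$, where $s=O_\eps(r)$, in which all additive $4p$-tuples are $O(\eps r)$-respected by $\phi'$. Fix $\eps$, in terms of $p$ and $d$, so that they are $r/2$-respected. Now $s=O(r)$, so we may fix a constant $\eta$ with $\eta s\leq r/16$.

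Theorem~\ref{bog}, applied to $A'$, gives a subspace $U$ of codimension $O(r)$ and a set $B\subseteq u_0+U$ of relative density at least $p^{-r/16-2}\geq p^{-r/8}$. For each $u\in B$, choose one representation $u=a_1+\dots+a_p$ with $a_i\in A'$, and put
\[\psi_u=\phi'_{a_1}+\dots+\phi'_{a_p}.\]
Any other representation changes this form by rank at most $r/2$, as we see by padding to an additive $4p$-tuple. Likewise, every additive quadruple in $B$ is $r/2$-respected by $\psi$. There are at least $p^{-r/2}|U|^3$ such quadruples.

Translate $B$ into $U$ and use the admissibility of $F$. After extending from $u_0+U$ to $G$, we get an affine map $\Psi:G\to E$ with $\|\psi_u-\Psi(u)\|\leq F$ for at least $p^{-F}|U|$ elements $u\in B$. Each of these has at least $p^{-O(r)}|G|^{p-1}$ representations. Therefore
\[\big\|\phi'_{a_1}+\dots+\phi'_{a_p}-\Psi(a_1+\dots+a_p)\big\|\leq F+r/2\]
for at least $p^{-F-O(r)}|G|^p$ tuples in $A'$. Fix $a_2,\dots,a_p$, and set
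\[\Phi(x)=\Psi(x+a_2+\dots+a_p)-\phi'_{a_2}-\dots-\phi'_{a_p}.\]
Since $\|\phi_x-\phi'_x\|=O(r)$, we have $\|\phi_x-\Phi(x)\|\leq F+O(r)$ for at least $p^{-F-O(r)}|G|$ elements $x\in A$.
\end{proof}

\section{Structure theorem for Freiman multihomomorphisms}

In the last two sections, a number is \emph{large} if it is at least $(c/2)^{O(1)}$, and a set is large if its density is.

\begin{proof}[Proof of Theorem~\ref{multihom}]
We use induction on $k$. The case $k=1$ is Theorem~\ref{pfr}(i). For $k\geq2$, write points as $(x,y)$ with $x\in G_1$ and $y=(y_2,\dots,y_k)$. By induction, for each $x$ in a large set $X$, the map $\varphi(x,\cdot)$ agrees with a multiaffine map $\Phi_x$ on a large subset $B_x$ of its domain. Let $\phi_x$ be the multilinear part of $\Phi_x$. We view it as a $k$-linear form on $G_2\times\dots\times G_k\times H^*$, so that its bias is the density of the $y$ with $\phi_x(y)=0$.

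Counting additive quadruples for each fixed $y$, we find a large set of additive quadruples $(x_1,\dots,x_4)$ in $X$ for which $\bigcap_iB_{x_i}$ is large. On this intersection $\sum_i(-1)^i\Phi_{x_i}$ vanishes, since $\varphi$ is a Freiman homomorphism in $x$. Summing over boxes shows that $\sum_i(-1)^i\phi_{x_i}$ has large bias. By Theorem~\ref{systems}, there is a map $L(x,y)$, affine in $x$ and multilinear in $y$, such that $D_x=\phi_x-L(x,\cdot)$ has large bias for a large set of $x\in X$.

For each such $x$, averaging gives a point $y'$ for which
\[B'_x=\{y\in B_x:D_x(y-y')=0\}\]
is large. Put $\psi=\varphi-L$. On $B'_x$, the map $\psi(x,\cdot)$ equals $\Phi_x(y)-L(x,y)-D_x(y-y')$. This is a multiaffine map with zero multilinear part, so the alternating sum of $\psi(x,\cdot)$ over any box in $B'_x$ vanishes. Counting boxes and fixing one corner $y^0$, we get a large set $B$ of points $(x,y)$ for which
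\[\psi(x,y)=\sum_{I\subsetneq\{2,\dots,k\}}\pm\,\psi(x,y_I,y^0_{I^c}),\]
with all arguments in $A$ and with signs depending only on $I$.

Each summand is a Freiman multihomomorphism in at most $k-1$ variables. We treat the sets $I$ in turn. Keep those $(x,y_I)$ which have a large fibre in $B$, apply the inductive hypothesis to the summand on this set, and shrink $B$ to the points where the summand agrees with the resulting multiaffine map. At the end, $B$ is still large, and $\psi$ agrees with a multiaffine map on it. Hence so does $\varphi$.
\end{proof}

\section{Inverse theorem for $\U^k$ norm}

The remaining deduction follows the usual lines~\cite{GT,GM}. We include it to show that the bounds stay polynomial. Let $G=\F_p^n$ and $m=k-1$. For a tuple $a$, write $\partial_a$ for the iterated derivative.

A \emph{cylinder product} on $G^m$ is a product of $\mathbb D$-valued functions, each independent of some variable. Let $g:G\to\mathbb D$, let $\alpha$ be an $m$-linear form and let $b$ be a cylinder product. Then $m$ applications of the Cauchy--Schwarz inequality give
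\begin{equation}\label{gcs}
\Big|\ex_{a\in G^m}g(a_1+\dots+a_m)\omega^{\alpha(a)}b(a)\Big|^{2^m}\leq\ex_{x\in G,\,a\in G^m}\partial_ag(x)\omega^{\alpha(a)}.
\end{equation}

\begin{proposition}\label{mlcorr}
Let $p$ be any prime and $k\geq3$. If $f:G\to\mathbb D$ has $\|f\|_{\U^k}\geq c$, then there is a $(k-1)$-linear form $\alpha$ such that
\begin{equation}\label{corr}
\ex_{x\in G,\,a\in G^{k-1}}\partial_af(x)\omega^{\alpha(a)}\geq(c/2)^{O(1)}.
\end{equation}
\end{proposition}

\begin{proof}
We have $\|f\|_{\U^k}^{2^k}=\ex_{a\in G^{k-2}}\|\partial_af\|_{\U^2}^4$. So there are a large set $A\subseteq G^{k-2}$ and a map $\varphi:A\to G$ such that $|\ex_x\partial_af(x)\omega^{\varphi(a)\cdot x}|$ is large for all $a\in A$.

Gowers's Cauchy--Schwarz argument (\cite[Proposition~6.1]{Gow}; see also the last section of~\cite{MilU4}) shows the following. If $g$ is $\mathbb D$-valued and $|\ex_x\partial_hg(x)\omega^{\chi(h)\cdot x}|\geq\gamma$ for all $h$ in a set of density $\beta$, then $\chi$ respects at least $(\beta\gamma)^{O(1)}|G|^3$ additive quadruples in that set. Apply this and Theorem~\ref{pfr}(i) to the large fibres of $A$, in each direction in turn. We may then assume that $\varphi$ is a Freiman multihomomorphism. Theorem~\ref{multihom} gives a multiaffine map $\Phi$ for which
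\[\ex_a\Big|\ex_x\partial_af(x)\omega^{\Phi(a)\cdot x}\Big|^2=\ex_{x,a,h}\partial_h\partial_af(x)\omega^{\Phi(a)\cdot h}\]
is large. Let $\alpha$ be the multilinear part of $(a,h)\mapsto\Phi(a)\cdot h$. Fix $x$, absorb the lower order terms into a cylinder product, and apply~\eqref{gcs} to the corresponding translate of $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{inverse}]
We use induction on $k$. The case $k=2$ is the usual Fourier estimate. Let $k\geq3$, take $\alpha$ from Proposition~\ref{mlcorr}, and let $\delta$ be the left-hand side of~\eqref{corr}.

We first recall the symmetry argument of Green and Tao~\cite{GT}. If $\beta$ is a bilinear form, $\beta^t$ is its transpose and $b_1,b_2,b_3$ are $\mathbb D$-valued, then
\[\Big|\ex_{u,v}b_1(u)b_2(v)b_3(u+v)\omega^{\beta(u,v)}\Big|^8\leq\bias(\beta-\beta^t).\]
Indeed, use Cauchy--Schwarz to double $u$ into $u,u'$, and substitute $v=z-u-u'$. For fixed $z$, the only factor depending on both $u$ and $u'$ is $\omega^{\beta(u',u)-\beta(u,u')}$. Two more applications of Cauchy--Schwarz give the bound.

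Apply this inequality in~\eqref{corr}, with $x$ and all but two of the $a_i$ fixed, and average. We get $\bias(\alpha-\alpha\circ\sigma)\geq\delta^8$ for every transposition $\sigma$ of the variables. As $p>m$, we may define
\[\alpha'=\frac1{m!}\sum_{\sigma\in S_m}\alpha\circ\sigma.\]
This form is symmetric, and by Lemma~\ref{lovett}, $T=\alpha'-\alpha$ has large bias.

Fixing $x$ in~\eqref{corr}, we get a translate $g$ of $f$ and a cylinder product $b$ such that
\[\Big|\ex_ag(a_1+\dots+a_m)\omega^{\alpha(a)}b(a)\Big|\geq\delta.\]
For every $a$ we have $\bias T=\ex_{a'}\omega^{T(a-a')}$. For fixed $a'$, the function $\omega^{T(a-a')-T(a)}$ is a cylinder product in $a$. Multiplying by $\bias T$ and fixing $a'$, we obtain a cylinder product $b'$ with
\[\Big|\ex_ag(a_1+\dots+a_m)\omega^{\alpha'(a)}b'(a)\Big|\geq\delta\bias T.\]

Let $q_0(x)=\alpha'(x,\dots,x)/m!$. Then $q_0(a_1+\dots+a_m)-\alpha'(a)$ is a sum of terms each missing a variable. So~\eqref{gcs}, applied to $g\omega^{q_0}$ and the zero form, shows that $\|g\omega^{q_0}\|_{\U^{k-1}}$ is large. By the inductive hypothesis, $g\omega^{q_0}$ has large correlation with the phase of a polynomial of degree at most $k-2$. Translating back completes the proof.
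\end{proof}

\end{document}
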